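\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\rt}{\mathbb{R}^{2}}
\newcommand{\br}{\bm{\rho}}
\newcommand{\bb}{\bm{\beta}}
\newcommand{\mm}{\bm{m}}
\newcommand{\bU}{\bm{U}}
\newcommand{\bs}{\bm{\sigma}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} #2\par\smallskip}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Multi-species Patlak-Keller-Segel system]{On the multi-species Patlak-Keller-Segel system: the sharp condition for global existence and the rate of infinite time aggregation}
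\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the parabolic-elliptic Patlak-Keller-Segel system for $n$ populations in $\rt$ with an arbitrary real symmetric interaction matrix $(a_{ij})$. We prove that all non-negative integrable data with masses $\beta_1,\dots,\beta_n$ generate global smooth solutions if and only if $\sum a_{ij}m_im_j\le 8\pi\sum m_i$ whenever $0\le m_i\le\beta_i$. No moment or entropy is assumed finite, and all equality cases are included. For non-negative matrices and critical masses, we then determine the long time behaviour of every solution with finite second moment. It approaches a rescaled solution of the Liouville system, and its maximum is asymptotic to a constant, which we compute, times $t^{(4-\gamma)/(\gamma-2)}$, where $2\pi\gamma=\min_i\sum_ja_{ij}\beta_j$. In the exceptional case $\gamma=4$ this power is replaced by $\ln t$.
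\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

This article concerns the multi-species Patlak-Keller-Segel system (PKS-system)
\begin{equation}\label{kss}
\begin{cases}
\partial_t\rho_i=\Delta\rho_i-\nabla\cdot(\rho_i\,b_i[\br]),\qquad b_i[\br]:=\sum_{j=1}^n a_{ij}\,\nabla N*\rho_j,&\text{in }\rt\times(0,T^*),\\
\rho_i(\cdot,0)=\rho_i^0\in L^1_+(\rt),& i\in I:=\{1,\dots,n\},
\end{cases}
\end{equation}
where $N(x)=-\frac1{2\pi}\ln|x|$. The model is due to Wolansky \cite{Wo}. The unknown $\rho_i$ is the density of the $i$-th population, which moves towards the $j$-th one if $a_{ij}>0$ and away from it if $a_{ij}<0$. The matrix $A=(a_{ij})$ is always real and symmetric. We write $A\ge0$ if all its entries are non-negative. We call it \emph{irreducible} if there is no $\emptyset\ne J\subsetneq I$ with $a_{ij}=0$ for all $i\in J$, $j\notin J$.

The masses $\beta_i=\int\rho_i^0>0$ are conserved. We ask for which $\bb=(\beta_1,\dots,\beta_n)$ all solutions are global, and how fast solutions aggregate at the threshold.

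For $n=1$, $a_{11}=1$, both answers are known. Solutions with finite entropy and second moment are global if $\beta<8\pi$ \cite{BDP}. They are also global if $\beta=8\pi$, and then they converge to a Dirac measure \cite{BCM}. Wei \cite{Wei} showed that a solution with merely integrable datum is global exactly when $\beta\le8\pi$. At mass $8\pi$, solutions concentrating at a scale of order $(\ln t)^{-1/2}$ were constructed in \cite{GM,DDDMW}. Buseghin and Collot \cite{BC} recently proved that all solutions with finite second moment behave in this way.

\subsection{The mass conditions for the PKS-system}
Let $[0,\bb]=\prod_i[0,\beta_i]$ and
\[
\Lambda(\mm):=8\pi\sum_{i}m_i-\sum_{i,j}a_{ij}m_im_j,\qquad
\Lambda_J(\bb):=8\pi\sum_{i\in J}\beta_i-\sum_{i,j\in J}a_{ij}\beta_i\beta_j\quad(J\subset I).
\]
The numbers $\Lambda_J(\bb)$ are the values of $\Lambda$ at the vertices of the box $[0,\bb]$. The system dissipates the free energy
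\[
\F(\br)=\sum_i\int\rho_i\ln\rho_i-\frac12\B(\br,\br),\qquad
\B(\bm f,\bm g):=\sum_{i,j}a_{ij}\iint N(x-y)f_i(x)g_j(y)\,dxdy .
\]
For $A\ge0$, Shafrir and Wolansky \cite[Theorem 4]{SW} proved that $\F$ is bounded from below, on densities with masses $\bb$, finite entropy and finite logarithmic moment, if and only if
\begin{equation}\label{SW}
\begin{cases}
\Lambda_I(\bb)=0,\quad \Lambda_J(\bb)\ge0\ \text{ for all }J\subset I,\\
a_{ii}+\Lambda_{J\setminus\{i\}}(\bb)>0\ \text{ whenever }\Lambda_J(\bb)=0\text{ and }i\in J.
\end{cases}
\end{equation}

\begin{Def}[\cite{KW}]
Let $A\ge0$. The mass $\bb$ is \emph{critical} if $\Lambda_I(\bb)=0$ and $\Lambda_J(\bb)>0$ for all $\emptyset\neq J\subsetneq I$.
\end{Def}

A critical mass satisfies \eqref{SW}. It also forces $A$ to be irreducible, since otherwise $\Lambda_I=\Lambda_J+\Lambda_{I\setminus J}>0$ for some $J$.

The earlier global existence theorems for \eqref{kss} assume finite entropy and second moment. Espejo, Vilches and Conca \cite{EVC} treated two species with a common chemical, away from the equality cases. Karmakar and Wolansky \cite{KW19} treated $A\ge0$ when $\Lambda_J(\bb)>0$ for all $J\ne\emptyset$. He and Tadmor \cite{HT} allowed entries of both signs, under strict inequalities for the matrix of positive parts $((a_{ij})_+)$. Our starting point is the article \cite{KW} of Karmakar and Wolansky. For $A\ge0$ with positive diagonal and critical $\bb$, they obtained a global solution and proved that it converges to a Dirac measure, with no rate.

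\subsection{The approach and the main difficulties}
The free energy cannot settle the existence problem. It is not defined on all of $L^1$, and it is unbounded from below in some equality cases. We use instead a Liouville theorem: a bounded ancient solution with masses $\mm$ has $\Lambda(\mm)\le0$. By Harnack's inequality, each population keeps some mass away from a possible singularity, and this takes care of all equality cases at once. The ingredients are familiar for one species. See \cite{SS,Na} for localized moments and $\varepsilon$-regularity, \cite{PQS,CLW} for the passage to ancient solutions, and for instance \cite{CS} for the use of positivity at a critical mass.

For the rate we begin, as in \cite{BC}, by showing that the solution approaches the family of steady states. The difficulty is that the scale of the steady state is selected in the distant region $|x|\sim\sqrt t$, and might oscillate quickly. In \cite{BC} this is resolved by a multi-scale analysis of the linearized flow. For systems the steady state is not explicit, and its components decay at different rates. We proceed differently and never differentiate the scale. Two inequalities at fixed time show that the free energy converges at the rate $t^{-1+o(1)}$. Hence the steady state describes the solution almost up to $|x|=\sqrt t$. The scale is then read from an almost conserved Gaussian moment. Gaussian weights appear in the monotonicity formulas of \cite{Wei,WWZ}, and the use of stability of the logarithmic Hardy-Littlewood-Sobolev inequality in this context goes back to Carlen and Figalli \cite{CF}.

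\subsection{Main results}
By the \emph{solution} of \eqref{kss} we mean the maximal mild solution of Proposition \ref{local}, which is smooth for $t>0$.

\begin{Th}\label{main1}
Let $A$ be any real symmetric matrix and $\bb\in(0,\infty)^n$. The following are equivalent.
\begin{itemize}
\item[(a)] For every $\br^0\in(L^1_+(\rt))^n$ with masses $\bb$, the solution is global.
\item[(b)] The same holds for every smooth, compactly supported $\br^0$ with masses $\bb$.
\item[(c)] $\Lambda(\mm)\ge0$ for all $\mm\in[0,\bb]$.
\end{itemize}
If $a_{ii}\ge0$ for all $i$, then {\rm(c)} holds if and only if $\Lambda_J(\bb)\ge0$ for all $J\subset I$. If $\Lambda_I(\bb)<0$, no solution is global.
\end{Th}

\begin{Rem}
In general it is not enough to test the vertices. If $a_{11}=a_{12}=1$, $a_{22}=-1$ and $\bb=(8\pi,9\pi)$, then all $\Lambda_J(\bb)\ge0$, but $\Lambda(8\pi,4\pi)<0$.
\end{Rem}

We write $\bar\rho=\sum_i\rho_i$, and similarly for other vectors. For the long time behaviour we assume
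\begin{equation}\label{data}
M_2:=\int|x|^2\bar\rho^{\,0}\,dx<\infty,\qquad\int x\,\bar\rho^{\,0}\,dx=0 .
\end{equation}
The second condition only fixes the origin. The next result extends the aggregation theorem of \cite{KW} to the whole range in which $\F$ is bounded from below. For reducible $A$ it applies to each irreducible block.

\begin{Th}\label{main2}
Let $A\ge0$ be irreducible, and assume \eqref{SW} and \eqref{data}. Then $\br(t)\to\bb\delta_0$ weakly in the sense of measures as $t\to\infty$.
\end{Th}

To state the rate, we put
\[
\gamma_i:=\frac1{2\pi}\sum_ja_{ij}\beta_j,\qquad\gamma:=\min_i\gamma_i .
\]
If $\bb$ is critical, then $4\pi\beta_i(\gamma_i-2)=\Lambda_{I\setminus\{i\}}(\bb)+a_{ii}\beta_i^2>0$ and $\sum_i\beta_i(4-\gamma_i)=0$. Thus $2<\gamma\le4$, and $\gamma=4$ only if all $\gamma_i=4$. As we shall see, the Liouville system
\begin{equation}\label{liouville}
\ln U_i=\sum_ja_{ij}\,N*U_j+\mathrm{const}_i,\qquad\int U_i=\beta_i,
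\end{equation}
then has a unique bounded radial solution $\bU$ with $\bar U(0)=1$, and
\[
\kappa:=\lim_{r\to\infty}r^{\gamma-2}\int_{|x|>r}\bar U\,dx\in(0,\infty).
\]

\begin{Th}\label{main3}
Let $A\ge0$, let $\bb$ be critical and assume \eqref{data}. There are $\lambda(t)>0$ and $\xi(t)\to0$ such that, as $t\to\infty$,
\[
\lambda(t)^2\br\big(\xi(t)+\lambda(t)\,\cdot\,,t\big)\to\bU\quad\text{in }L^1(\rt)\cap L^\infty(\rt).
\]
The error in $L^1$ is $O(t^{-1/2+\eta})$ for every $\eta>0$. Moreover $\|\bar\rho(t)\|_\infty\sim\lambda(t)^{-2}$, and
\begin{itemize}
\item[(a)] if $\gamma<4$, then
$\displaystyle\ \lambda(t)^{-2}\sim\Big(\frac{\kappa\,\Gamma(2-\gamma/2)}{M_2}\Big)^{\frac2{\gamma-2}}(4t)^{\frac{4-\gamma}{\gamma-2}}$;
\item[(b)] if $\gamma=4$, then
$\displaystyle\ \lambda(t)^{-2}\sim\frac{\bar\beta^{\,2}}{\pi M_2}\ln t$.
\end{itemize}
\end{Th}

\begin{Rem}
For $n=1$, (b) is the rate of \cite{BC}, where sharper bounds on the remainder are also proved. For systems this rate is exceptional. In the two species model $a_{ij}=\chi_i\chi_j$ of \cite{EVC}, case (a) occurs as soon as $\chi_1\ne\chi_2$. If $a_{11}=a_{22}=0$ and $a_{12}=1$, the critical masses are given by $\beta_1^{-1}+\beta_2^{-1}=(4\pi)^{-1}$, and $\gamma=\min_i\beta_i/2\pi$. So every positive exponent occurs in (a).

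We do not determine the rate when $\Lambda_J(\bb)=0$ for some $\emptyset\ne J\subsetneq I$, nor the long time behaviour outside the setting of Theorem \ref{main2}.
\end{Rem}

Section \ref{sec:prelim} collects the tools. Theorems \ref{main1} and \ref{main2} are proved in Sections \ref{sec:global} and \ref{sec:conc}. Sections \ref{sec:steady}--\ref{sec:rate} contain the proof of Theorem \ref{main3}. Two results on the Liouville system are proved in the appendix.

\section{Notations and preliminaries}\label{sec:prelim}

Integrals with no domain are over $\rt$, and $B_R(x)$ is the open disc, with $B_R=B_R(0)$. The letters $c,C$ denote positive constants, and $f\asymp g$ means $cg\le f\le Cg$. We set $w(x)=\ln(2+|x|)$. We often use the elementary bounds
\begin{gather}
\|\nabla N*f\|_\infty\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2},\label{drift}\\
-w(y)-\ln\big(1+|x-y|^{-1}\big)\le\ln|x-y|-w(x)\le w(y).\label{log}
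\end{gather}

\subsection{Local theory}

\begin{Prop}\label{local}
For $\br^0\in(L^1_+(\rt))^n$ with masses $\bb$, there is a unique maximal mild solution $\br\in C([0,T^*);L^1)\cap C((0,T^*);L^{4/3})$ with $t^{1/4}\|\br(t)\|_{4/3}\to0$ as $t\to0$. It is smooth and positive for $t>0$, belongs to $C((0,T^*);L^\infty)$ and conserves the masses. There is $c=c(A,\bb)>0$ such that $L(t):=\|\bar\rho(t)\|_\infty$ satisfies
\begin{equation}\label{forward}
t+c/L(t)<T^*\quad\text{and}\quad L(s)\le2L(t)\ \text{ for } t\le s\le t+c/L(t).
\end{equation}
\end{Prop}

This is the standard contraction argument; see \cite{Wei,BC} for $n=1$. It uses only heat kernel bounds, $\|\nabla N*f\|_4\le C\|f\|_{4/3}$ and \eqref{drift}, so it applies componentwise for any $A$. In particular \eqref{forward} follows from Duhamel's formula, which gives $L(s)\le L(t)+C\sqrt{s-t}\,\sup_{[t,s]}L^{3/2}$.

We also use two facts on the linear equation $\partial_tf=\Delta f-\nabla\cdot(fb)$ with bounded $b$ \cite{AS}. Bounded solutions satisfy interior H\"older estimates, and non-negative solutions satisfy the parabolic Harnack inequality. The constants depend on $b$ only through $\sup|b|$.

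\subsection{Localized moments}
Let $\varphi$ be smooth and bounded together with its derivatives. By the symmetry of $A$,
\begin{equation}\label{weak}
\frac d{dt}\int\varphi\bar\rho=\Q(\varphi;\br):=\int\Delta\varphi\,\bar\rho-\sum_{i,j}\frac{a_{ij}}{4\pi}\iint k_\varphi(x,y)\rho_i(x)\rho_j(y)\,dxdy,
\end{equation}
where $k_\varphi(x,y)=(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)/|x-y|^2$. In particular $|\Q(\varphi;\br)|\le C\|D^2\varphi\|_\infty$.

\begin{Lem}\label{virial}
Let $\psi$ be smooth, equal to $|x|^2$ in $B_1$ and constant outside $B_2$, and put $\psi_R=R^2\psi(\cdot/R)$. Let $\br\in(L^1_+(\rt))^n$ have masses in $[0,\bb]$, and let $\mm(R)=\int_{B_R}\br$. Then
\[
\Big|\Q(\psi_R;\br)-\frac{\Lambda(\mm(R))}{2\pi}\Big|\le C\int_{B_{2R}\setminus B_R}\bar\rho+\frac CR\int_{B_R}|x|\bar\rho\int_{|x|\ge2R}\bar\rho,\qquad C=C(A,\bb,\psi).
\]
\end{Lem}

\begin{proof}
We have $\Delta\psi_R=4$ in $B_R$ and $k_{\psi_R}=2$ in $B_R\times B_R$, which gives the main term. Both functions vanish when all their arguments lie outside $B_{2R}$. If $|x|<R$ and $|y|\ge2R$, then $|k_{\psi_R}(x,y)|\le2|x|/R$. In the remaining cases one argument lies in $B_{2R}\setminus B_R$, and both functions are bounded independently of $R$.
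\end{proof}

Unless stated otherwise, $\psi$ is also radially non-decreasing with $\psi\le|x|^2$. Then $\min(|x|^2,R^2)\le\psi_R\le\min(|x|^2,4R^2)$. For a solution with masses $\mm$ and a fixed $\xi\in\rt$, the lemma shows that $W_R(t)=\int\psi_R(x-\xi)\bar\rho(x,t)\,dx$ satisfies
\begin{equation}\label{WR}
\Big|W_R'-\frac{\Lambda(\mm)}{2\pi}\Big|\le C\int_{|x-\xi|\ge R}\bar\rho\le\frac C{R^2}W_R .
\end{equation}
If $\Lambda(\mm)=0$, this gives
\begin{equation}\label{WR2}
e^{-Ct/R^2}W_R(0)\le W_R(t)\le e^{Ct/R^2}W_R(0).
\end{equation}
Letting $R\to\infty$, we see that the second moment is then conserved. If it is finite, the center of mass is conserved too: apply \eqref{weak} to linear functions cut off at distance $R$, whose Hessians are $O(1/R)$.

\subsection{The free energy}
For $t>0$, a solution with finite second moment has finite free energy and satisfies the usual identity (see \cite[Section 2]{HT})
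\[
\F(\br(t_1))-\F(\br(t_2))=\int_{t_1}^{t_2}\D(t)\,dt,\qquad\D:=\sum_i\int\frac{|j_i|^2}{\rho_i},\qquad j_i:=\nabla\rho_i-\rho_ib_i[\br].
\]
Note that $\partial_t\rho_i=\nabla\cdot j_i$. If $A\ge0$, \eqref{SW} holds and the solution is global, then the lower bound of \cite{SW} and the Cauchy-Schwarz inequality give
\begin{equation}\label{flux}
\int_1^\infty\D\,dt<\infty,\qquad\|j_i(t)\|_1^2\le\beta_i\D(t).
\end{equation}
The system, the masses and $\int\D\,dt$ are invariant under the scaling $\br\mapsto\lambda^2\br(\xi+\lambda x,t_0+\lambda^2t)$. So is $\F$ if $\Lambda_I(\bb)=0$.

\section{Global in time existence: the sharp condition}\label{sec:global}

\subsection{Ancient solutions and a regularity criterion}

\begin{Lem}\label{ancient}
Let $\br$ be a bounded, continuous, non-negative distributional solution of the equations in \eqref{kss} on $\rt\times(-\infty,0]$, with masses in $[0,\bb]$ at all times. Then its mass vector $\mm$ is constant, and $\Lambda(\mm)\le0$.
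\end{Lem}

\begin{proof}
The drifts are bounded by \eqref{drift}. Testing each equation with a cut off at distance $R\to\infty$ shows that $\mm$ is constant, and then \eqref{WR} holds. Suppose $\Lambda(\mm)>0$. We integrate $(e^{Ct/R^2}W_R)'\ge e^{Ct/R^2}\Lambda(\mm)/2\pi$ over $(-R^2,0)$ and obtain $W_R(0)\ge cR^2$ for all $R$. But $R^{-2}W_R(0)\to0$ as $R\to\infty$, by dominated convergence.
\end{proof}

\begin{Prop}\label{reg}
Let $\mm^*\in[0,\bb]$ be such that $\Lambda>0$ on $[0,\mm^*]\setminus\{0\}$. There is $C=C(A,\bb,\mm^*)$ with the following property. If $\br$ is a solution with masses $\bb$, if $R^2<t_0<T^*$, and if
\[
\int_{B_R(x_0)}\rho_i(x,t)\,dx\le m_i^*\quad\text{for all }i\in I,\ t\in[t_0-R^2,t_0],
\]
then $\bar\rho(x_0,t_0)\le CR^{-2}$.
\end{Prop}

\begin{proof}
By scaling and translation we take $R=1$ and $(x_0,t_0)=(0,0)$. Suppose that $\bar\rho^k(0,0)\to\infty$ for a sequence of such solutions. Put $d(x,t)=1-\max(|x|,|t|^{1/2})$, and let $(x_k,t_k)$ maximize $d^2\bar\rho^k$ on $\overline{B_1}\times[-1,0]$. Let $d_k$ and $L_k$ be the values of $d$ and $\bar\rho^k$ there. Then $R_k:=d_k\sqrt{L_k}/2\to\infty$. If $|x-x_k|\le d_k/2$ and $0\le t_k-t\le d_k^2/4$, then $d\ge d_k/2$, and so $\bar\rho^k\le4L_k$.

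The rescaled solutions $L_k^{-1}\br^k(x_k+L_k^{-1/2}x,\,t_k+L_k^{-1}t)$ are therefore bounded by $4$ on $B_{R_k}\times[-R_k^2,0]$. By \eqref{drift}, their drifts are uniformly bounded on $B_{R_k/2}\times[-R_k^2,0]$. By the H\"older estimates, a subsequence converges locally uniformly on $\rt\times(-\infty,0]$. The drifts converge to those of the limit, because the mass outside $B_r$ contributes $O(1/r)$ to them on compact sets. The limit is a solution as in Lemma \ref{ancient}. Its total density at $(0,0)$ is $1$, so its mass vector lies in $[0,\mm^*]\setminus\{0\}$. This contradicts that lemma.
\end{proof}

We fix $0<\varepsilon_0\le\min_i\beta_i$ so small that $\mm^*=(\varepsilon_0,\dots,\varepsilon_0)$ is admissible. We refer to this case of Proposition \ref{reg} as \emph{$\varepsilon$-regularity}.

\subsection{Proof of Theorem \ref{main1}}
Clearly (a) implies (b).

\step1{(c) implies (a).}
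Suppose $T:=T^*<\infty$. We apply \eqref{weak} to a function which vanishes in $B_{R/2}$ and equals $1$ outside $B_R$. For large $R$, this gives $\int_{|x|>R}\bar\rho(t)\le\varepsilon_0$ for all $t<T$. By $\varepsilon$-regularity, $\bar\rho$ is bounded on $\{|x|>R+1\}\times[T/2,T)$. Hence the drifts are bounded on $\{|x|>R+2\}\times[T/2,T)$. By positivity and Harnack's inequality, there is $c>0$ such that all $\rho_i\ge c$ on the two discs $B_1(\pm(R+5)e_1)$ for $t\in[3T/4,T)$.

Every unit disc is disjoint from one of these two discs. So there is $\theta\in(0,1)$ with
\[
\int_{B_1(x_0)}\rho_i(t)\le\theta\beta_i\qquad\text{for all }x_0\in\rt,\ t\in[3T/4,T),\ i\in I.
\]
For $\mm\in[0,\theta\bb]\setminus\{0\}$, condition (c) gives
\[
\Lambda(\mm)=\theta^2\Lambda(\mm/\theta)+8\pi(1-\theta)\bar m>0.
\]
By Proposition \ref{reg}, $\bar\rho$ is bounded on $\rt\times[7T/8,T)$. This contradicts \eqref{forward}.

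\step2{(b) implies (c).}
Suppose that (b) holds and that $\Lambda(\mm)<0$ for some $\mm\in[0,\bb]$. Let $\phi\in C_c^\infty(B_1)$ be a probability density. For $0<\delta<1/8$ we take
\[
\rho_i^0(x)=m_i\delta^{-2}\phi(x/\delta)+(\beta_i-m_i)\phi(x-10e_1).
\]
All constants in this step are independent of $\delta$. By \eqref{weak}, the mass of $\bar\rho(t)$ in $\{1/4\le|x|\le5\}$ is at most $Ct$. For $t$ below some $t_1>0$, $\varepsilon$-regularity with $R=\sqrt t/2$ gives $\bar\rho\le C/t$ in $\{1/2\le|x|\le4\}$. By \eqref{drift}, $|b_i[\br]|\le C$ in $\{1\le|x|\le2\}$. We can now test each equation separately with a cut off between $B_1$ and $B_2$, and obtain $\int_{B_1}\br(t)=\mm+O(t)$.

We apply Lemma \ref{virial} with $R=1$ and a function $\psi\ge0$ which vanishes outside $B_2$. The moment $W=\int\psi\bar\rho$ satisfies $W(0)\le C\delta^2$ and $|W'|\le C$. Hence $\int_{B_1}|x|\bar\rho\le C(\delta^2+t)^{1/2}$, and
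\[
W'(t)\le\frac{\Lambda(\mm)}{2\pi}+C(\delta+\sqrt t)\qquad(0<t\le t_1).
\]
Thus $W(t_2)\le C\delta^2+t_2\Lambda(\mm)/4\pi$ for some fixed $t_2>0$ and all small $\delta$. The right side is negative for small $\delta$, a contradiction.

\step3{The remaining assertions.}
For $\mm\in[0,\bb]$, let $p_J=\prod_{i\in J}\frac{m_i}{\beta_i}\prod_{i\notin J}(1-\frac{m_i}{\beta_i})$. Multilinear interpolation between the vertices gives
\begin{equation}\label{vertices}
\Lambda(\mm)=\sum_{J\subset I}p_J\Lambda_J(\bb)+\sum_ia_{ii}m_i(\beta_i-m_i).
\end{equation}
This proves the assertion for $a_{ii}\ge0$. Finally, suppose that $\Lambda_I(\bb)<0$ and a solution is global. Integrating \eqref{WR} over $(0,R^2)$ gives $W_R(0)\ge cR^2$, which is false for large $R$. \qed

\section{Concentration as $t\to\infty$}\label{sec:conc}

From now on $A\ge0$, and \eqref{SW} and \eqref{data} hold. The solution is global by Theorem \ref{main1}. Constants may depend on the solution, but not on time.

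\begin{proof}[Proof of Theorem \ref{main2}]
Let $t_k\to\infty$. Since the second moment is conserved, along a subsequence $\rho_i(t_k)$ converges weakly to a measure $\mu_i$ of mass $\beta_i$. The measure $\bar\mu$ has finite second moment and center of mass $0$. By \eqref{flux}, $\rho_i(t_k+s)\to\mu_i$ against bounded Lipschitz functions, uniformly for $|s|\le1$. Let $S=\{x_l\}$ be the finite set of points with $\bar\mu(\{x_l\})\ge\varepsilon_0$, and let $\mm^l=\bm\mu(\{x_l\})$.

\step1{The regular part.}
By $\varepsilon$-regularity and the H\"older estimates, the densities and the drifts converge locally uniformly in $(\rt\setminus S)\times(-\frac12,\frac12)$. Thus $\mu_i=f_i\,dx+\sum_lm_i^l\delta_{x_l}$. By \eqref{flux}, $\nabla f_i=f_ib_i[\bm\mu]$ on the connected set $\rt\setminus S$. Together with \eqref{log}, this gives
\[
f_i=C_i\exp\Big(\sum_ja_{ij}N*\mu_j\Big)\ge c\,C_i(2+|x|)^{-\gamma_i},\qquad C_i\ge0.
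\]
As the second moment is finite, $f_i=0$ unless $\gamma_i>4$.

\step2{The atoms.}
By \eqref{weak}, $\int_0^1\Q(\psi_r(\cdot-x_l);\br(t_k+s))\,ds\to0$. For small $r$, we let $k\to\infty$ in Lemma \ref{virial} and get
\[
|\Lambda(\bm\mu(B_r(x_l)))|\le C\bar\mu\big(B_{2r}(x_l)\setminus\{x_l\}\big).
\]
Letting $r\to0$ gives $\Lambda(\mm^l)=0$.

\step3{Conclusion.}
Since $\beta_i=\int f_i+\sum_lm_i^l$, Step 2 yields
\[
0=\sum_i\beta_i(8\pi-2\pi\gamma_i)=2\pi\sum_i(4-\gamma_i)\int f_i-\sum_l\sum_{i,j}a_{ij}m_i^l(\beta_j-m_j^l).
\]
Every term on the right is non-positive, hence zero. So $\bm f=0$ and $S\neq\emptyset$. Moreover, $m_i^1>0$ and $a_{ij}>0$ imply $m_j^1=\beta_j$. Irreducibility gives $\mm^1=\bb$, and the center of mass gives $x_1=0$.
\end{proof}

\section{The critical case: convergence to the steady states}\label{sec:steady}

In the rest of the article $\bb$ is critical, and
\[
\alpha_i:=\frac{\gamma_i-2}2,\qquad\alpha:=\min_i\alpha_i\in(0,1].
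\]

\subsection{The steady states}
A \emph{steady state} is a non-zero, bounded, continuous, non-negative $\bU$ with masses in $[0,\bb]$ such that $\nabla U_i=U_ib_i[\bU]$ in distributions.

\begin{Prop}\label{steady}
Every steady state has masses $\bb$ and solves \eqref{liouville}. After a translation, its components are smooth, positive, radial and strictly decreasing, and $|x|^{\gamma_i}U_i(x)$ has a positive finite limit as $|x|\to\infty$. Any two steady states differ by a translation and a dilation $\bU\mapsto l^2\bU(l\,\cdot)$.
\end{Prop}

The existence of a steady state is a by-product of Step 1 in the proof of Proposition \ref{profile}. We denote by $\bU$ the radial one with $\bar U(0)=1$. If $\gamma=4$, direct substitution shows that $U_i=\frac{\beta_i}{\pi}l^2(l^2+|x|^2)^{-2}$ with $l^2=\bar\beta/\pi$. In that case $\kappa=\bar\beta^{\,2}/\pi$.

Let $\mathcal H$ be the Hilbert space with norm $\|\bm g\|^2=\sum_i\int U_ig_i^2$, and write $\bU\bm g=(U_ig_i)_i$. Dilations and translations give the elements
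\[
z_i^0=2+x\cdot\nabla\ln U_i,\qquad z_i^k=\partial_k\ln U_i\quad(k=1,2).
\]
Since $\nabla\ln U_i=-\frac{x}{2\pi|x|^2}\sum_ja_{ij}\int_{B_{|x|}}U_j$, the functions $z_i^k$ and $(1+|x|)\nabla z_i^k$ are bounded. Let $\mathcal Z\subset\mathcal H$ be spanned by $\bm z^0,\bm z^1,\bm z^2$ and the constant vectors.

\begin{Prop}\label{gap}
The form $\bm g\mapsto\B(\bU\bm g,\bU\bm g)$ is bounded on $\mathcal H$. There is $\nu\in(0,1)$ such that $\B(\bU\bm g,\bU\bm g)\le(1-\nu)\|\bm g\|^2$ for all $\bm g\perp\mathcal Z$.
\end{Prop}

Radial symmetry for Liouville systems is proved in \cite{CSW}. Uniqueness and non-degeneracy for invertible $A$ are due to Lin and Zhang \cite{LZ}. Our matrix may be singular and we need the sign of the second variation, so we prove both propositions in the appendix.

\subsection{Convergence up to scaling}

\begin{Prop}\label{profile}
For large $t$ there are bounded $\lambda(t)>0$ and $\xi(t)\in\rt$ such that $\bs(t):=\lambda^2\br(\xi+\lambda\,\cdot\,,t)\to\bU$ in $L^1\cap L^\infty$ as $t\to\infty$, and
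\begin{equation}\label{orth}
\sum_i\int(\sigma_i-U_i)z_i^k=0,\qquad k=0,1,2.
\end{equation}
\end{Prop}

\begin{proof}
The conservation of the second moment gives $L(t)\ge c_0>0$. We fix $0<c_1\le c_0/2$ smaller than the constant in \eqref{forward}. Call $t\ge2$ \emph{good} if $L(s)\le2L(t)$ for $t-c_1/L(t)\le s\le t$. There are arbitrarily large good times. Indeed, let $t$ maximize $(s-T)L(s)$ over $s\in[T,T+1]$, where $T\ge2$. Then $c_1/L(t)\le(t-T)/2$, and so $t$ is good.

\step1{Convergence near good times.}
Let $t_k\to\infty$ be good and put $L_k=L(t_k)$. Choose $x_k$ with $\bar\rho(x_k,t_k)/L_k\to1$. The solutions $L_k^{-1}\br(x_k+L_k^{-1/2}x,\,t_k+s/L_k)$ are bounded by $2$ for $|s|\le c_1$. Hence they are uniformly H\"older continuous on $\rt\times[-c_1/2,c_1]$, and a subsequence converges locally uniformly there, together with the drifts. By \eqref{flux} and scale invariance, their fluxes $j_i$ tend to $0$ in $L^1$ in space and time. So the limit is independent of $s$ and is a steady state. Its total density attains the maximum value $1$ at the origin, so it is $\bU$.

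No mass is lost in the limit. The convergence therefore holds in $L^1$, uniformly for $s\in[-c_1/2,c_1]$. By the H\"older bound, it holds in $L^\infty$ as well.

\step2{All large times.}
By Step 1, $L(t_k+s/L_k)/L_k\to1$ uniformly for $s\in[-c_1/2,c_1]$. Consequently, if $t$ is good and large enough, then $t+c_1/L(t)$ is good. Iterating, we get a sequence of good times, which tends to infinity because $L$ is locally bounded. Step 1 applied to this sequence covers all large times. This proves the convergence, without \eqref{orth}.

\step3{Adjusting the parameters.}
The map $(\bs,l,p)\mapsto\big(\sum_i\int\sigma_i(y)z_i^k((y-p)/l)\,dy\big)_{k=0,1,2}$ and its derivatives in $(l,p)$ are continuous on $(L^1)^n\times(0,\infty)\times\rt$. At $(\bU,1,0)$, its Jacobian matrix in $(l,p)$ is the Gram matrix of the $\bm z^k$ in $\mathcal H$, which is invertible. By the implicit function theorem, we achieve \eqref{orth} by passing to $l^2\bs(p+l\,\cdot)$, with $(l,p)\to(1,0)$ as $t\to\infty$. Finally, $\bar\sigma\ge c$ on $B_1$, so $M_2=\int|\xi+\lambda x|^2\bar\sigma\ge c(|\xi|^2+\lambda^2)$.
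\end{proof}

\section{Decay of the free energy}\label{sec:energy}

For $\bs,\bs'$ with masses $\bb$, we write
\[
H(\bs|\bs')=\sum_i\int\sigma_i\ln\frac{\sigma_i}{\sigma_i'}=\sum_i\int\sigma_i'\,h\Big(\frac{\sigma_i}{\sigma_i'}-1\Big),\qquad h(s)=(1+s)\ln(1+s)-s .
\]
We recall Pinsker's inequality $\|\bs-\bs'\|_1^2\le CH(\bs|\bs')$, and that
\begin{equation}\label{hell}
(\sqrt u-1)^2\le h(u-1)\le C(1+\ln_+u)(\sqrt u-1)^2\qquad(u\ge0).
\end{equation}
Young's inequality $uv\le h(u-1)+e^v-1$, with $u=\sigma_i/U_i$ and $v=\alpha w$, gives
\begin{equation}\label{young}
\int_{|x|>R}w\,(\bar\sigma+\bar U)\le C\big(H(\bs|\bU)+(1+R)^{-\alpha}\big)\qquad(R\ge0).
\end{equation}
The \emph{Gibbs state} $\bm G$ of $\bs$ is defined by $G_i=C_i\exp(\sum_ja_{ij}N*\sigma_j)$ and $\int G_i=\beta_i$. If $\bs$ is bounded and $\int w\bar\sigma<\infty$, then \eqref{log} gives
\begin{equation}\label{gibbs}
G_i\asymp(1+|x|)^{-\gamma_i},
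\end{equation}
with constants depending on $\bs$ only through upper bounds for $\|\bar\sigma\|_\infty$ and $\int w\bar\sigma$.

\subsection{A stability estimate}
The next lemma turns the spectral gap into a nonlinear estimate, in the manner of Bianchi and Egnell \cite{BE}.

\begin{Lem}\label{stab}
Let $\bs$ be non-negative, with masses $\bb$ and finite second moment. Assume $\bar\sigma\le2$ and \eqref{orth}. If $\epsilon:=\|\bs-\bU\|_1$ is small enough, then
\[
\F(\bs)-\F(\bU)\asymp H(\bs|\bU)\qquad\text{and}\qquad H(\bs|\bU)\le CH(\bs|\bm G).
\]
The smallness threshold and the constants depend only on $A$ and $\bb$.
\end{Lem}

\begin{proof}
Put $\bm f=\bs-\bU$ and $H=H(\bs|\bU)$; we may assume $H>0$. By \eqref{liouville},
\begin{equation}\label{expand}
\F(\bs)-\F(\bU)=H-\tfrac12\B(\bm f,\bm f).
\end{equation}
For a small $\delta>0$, write $\bm f=\bU\bm g+\bm f^\sharp$, where $g_i=f_i/U_i$ on $\{|f_i|\le\delta U_i\}$ and $g_i=0$ elsewhere. Let $H^\flat$ be the contribution of the sets $\{|f_i|\le\delta U_i\}$ to $H=\sum_i\int U_ih(f_i/U_i)$, and let $H^\sharp=H-H^\flat$. Then
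\[
\|\bm g\|^2\le(2+C\delta)H^\flat,\qquad\|\bm f^\sharp\|_1\le\min(\epsilon,C_\delta H)\le C_\delta\sqrt{\epsilon H}.
\]

\step1{The quadratic term.}
Set $\|\bm f\|_*=\|\bm f\|_{4/3}+\|w\bm f\|_1$. By H\"older's inequality, $\|\bU\bm g\|_*\le C\|\bm g\|\le C\sqrt H$. Since $\bm f^\sharp$ is bounded, $\|\bm f^\sharp\|_{4/3}\le C_\delta H^{3/4}$. Splitting at $R=H^{-1/\alpha}$ and using \eqref{young}, we get $\|w\bm f^\sharp\|_1\le C_\delta H\ln(2+H^{-1/\alpha})$. Hence $\|\bm f^\sharp\|_*\le C_\delta(H+H^{3/4})$.

We have $|\ln|x-y||\le w(x)+w(y)+\ln_+\frac1{|x-y|}$, and therefore
\[
|\B(\bm f',\bm f'')|\le C\big(\|\bm f'\|_1\|\bm f''\|_*+\|\bm f'\|_*\|\bm f''\|_1\big).
\]
Using also $\epsilon\le C\sqrt H$, we obtain
\[
|\B(\bm f,\bm f)-\B(\bU\bm g,\bU\bm g)|\le C\big(\|\bm f^\sharp\|_1\sqrt H+\epsilon\|\bm f^\sharp\|_*\big)\le C_\delta\sqrt\epsilon\,H .
\]
By \eqref{orth} and the equality of the masses, the projection of $\bm g$ on $\mathcal Z$ has norm at most $C\|\bm f^\sharp\|_1$. Proposition \ref{gap} now gives
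\begin{equation}\label{Bff}
-(C+\theta)H\le\B(\bm f,\bm f)\le2(1-\nu)H^\flat+\theta H,\qquad\theta:=C\delta+C_\delta\sqrt\epsilon .
\end{equation}
We can make $\theta$ as small as we wish by choosing first $\delta$ and then $\epsilon$. With \eqref{expand}, this proves the first assertion.

\step2{Comparison with the Gibbs state.}
By \eqref{liouville}, $\ln(G_i/U_i)-\sum_ja_{ij}N*f_j$ is constant. So for $\bs'=\bU+(1-\nu)\bm f$,
\[
H(\bs|\bm G)\ge H(\bs|\bm G)-H(\bs'|\bm G)=H-H(\bs'|\bU)-\nu\B(\bm f,\bm f).
\]
Taylor's formula and the convexity of $h$ give $H(\bs'|\bU)\le((1-\nu)^2+C\delta)H^\flat+(1-\nu)H^\sharp$. By \eqref{Bff},
\[
H(\bs|\bm G)\ge\nu^2H^\flat+\nu H^\sharp-C\theta H\ge\tfrac12\nu^2H.\qedhere
\]
\end{proof}

\subsection{The decay estimate}

\begin{Prop}\label{decay}
For every $\eta>0$, we have $H(\bs(t)|\bU)\le C_\eta t^{\eta-1}$ for large $t$.
\end{Prop}

\begin{proof}
Put $H=H(\bs(t)|\bU)$ and $E(t)=\F(\br(t))-\F(\bU)$. By Lemma \ref{stab} and scale invariance, $E\asymp H$ for large $t$. Since $E$ is non-increasing, $H$ is bounded. Hence $\int w\bar\sigma\le C$ by \eqref{young}, and \eqref{gibbs} holds uniformly in $t$. We also have $\int|x|^2\bar\sigma\le C\lambda^{-2}$.

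Let $0<\eta<1/4$. We claim that, for large $t$,
\begin{equation}\label{loj}
2E(t)\le t\,\D(t)+t^{4\eta-1}.
\end{equation}
Since $E'=-\D$ almost everywhere, the claim gives $(t^2E)'\le t^{4\eta}$, and the proposition follows. As $E$ is bounded, we only need to prove \eqref{loj} when $\D(t)\le1$.

\step1{A Hardy inequality.}
Let $v_i=\sqrt{\sigma_i/G_i}$, so that $4\sum_i\int G_i|\nabla v_i|^2=\lambda^2\D$. Let $k_i$ be the mean of $v_i$ on $B_2$; then $0\le k_i\le C$. If $v(1)=0$, integration by parts gives
\[
\int_1^\infty v^2r^{-\gamma_i-1}dr\le4\gamma_i^{-2}\int_1^\infty(v')^2r^{1-\gamma_i}dr.
\]
We apply this along rays to $v_i-k_i$, cut off so as to vanish on $B_1$, and use Poincar\'e's inequality on $B_2$. In view of \eqref{gibbs}, the result is $\int G_i(v_i-k_i)^2(1+|x|)^{-2}\le C\lambda^2\D$. In particular
\begin{equation}\label{hardy}
\int_{B_R}\big(\sqrt{\sigma_i}-k_i\sqrt{G_i}\big)^2\le CR^2\lambda^2\D\qquad(R\ge1).
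\end{equation}

\step2{If $\D(t)\le1$, then $\lambda(t)\ge ct^{-2/\alpha}$.}
We may assume that $\lambda$ is small. We apply Lemma \ref{virial} to $\bs$ with $R=\lambda^{-1/2}$, and put $\vartheta=\int_{|x|>R}\bar\sigma$. Since $\Q(\psi_R;\bs)=-\sum_i\int\nabla\psi_R\cdot(\nabla\sigma_i-\sigma_ib_i[\bs])$, we have $|\Q(\psi_R;\bs)|\le CR\lambda$. By \eqref{hardy} and \eqref{gibbs}, the mass of $\bar\sigma$ in $B_{2R}\setminus B_R$ is at most $C(R^2\lambda^2+R^{-2\alpha})$.

Because $\int w\bar\sigma\le C$, both $\vartheta$ and $R^{-1}\int_{B_R}|x|\bar\sigma$ tend to $0$ as $R\to\infty$, uniformly in $t$. Also $\Lambda(\bb)=0$ and $\partial_i\Lambda(\bb)=-8\pi\alpha_i<0$, so $\Lambda(\mm(R))\ge c\vartheta$. The last term in Lemma \ref{virial} can thus be absorbed, and
\[
\vartheta\le C(R\lambda+R^2\lambda^2+R^{-2\alpha})\le C\lambda^{\alpha/2}.
\]
On the other hand, $\inf_{\xi}\int\min(|x-\xi|^2,1)\bar\rho^{\,0}>0$. Hence \eqref{WR2}, with radius $\sqrt t$ and center $\xi(t)$, gives
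\[
c\le\int\min(|x-\xi(t)|^2,t)\,\bar\rho(t)\le\bar\beta\lambda+t\vartheta\le Ct\lambda^{\alpha/2}.
\]

\step3{Proof of \eqref{loj}.}
Since $\|\sqrt{\sigma_i}\|_2=\|\sqrt{G_i}\|_2$, we have $\|\sqrt{\sigma_i}-\sqrt{G_i}\|_2\le2\|\sqrt{\sigma_i}-k_i\sqrt{G_i}\|_2$. We use \eqref{hardy} in $B_R$, and the second moment and \eqref{gibbs} outside. For all $R\ge1$, this gives
\[
X:=\sum_i\|\sqrt{\sigma_i}-\sqrt{G_i}\|_2^2\le C\big((\lambda R)^2\D+(\lambda R)^{-2}+R^{-2\alpha}\big).
\]
For $1\le K\le R$, the first inequality in \eqref{hell} yields
\[
c(R/K)^{-2\alpha}\le\int_{|x|>R/K}\bar U\le2\int_{|x|>R/K}\bar\sigma+2H\le CK^2(\lambda R)^{-2}+2H.
\]
We choose $(\lambda R)^2=t^{1-\eta}$ and $K=t^\eta$, which is allowed for large $t$ because $\lambda$ is bounded. Then
\[
X\le C\big(t^{1-\eta}\D+t^{3\eta-1}+t^{-2\alpha\eta}H\big).
\]
By Lemma \ref{stab}, \eqref{hell} and \eqref{gibbs}, $H\le C\sum_i\int w(\sqrt{\sigma_i}-\sqrt{G_i})^2$. We split this integral at $R_1=t^{1+4/\alpha}$. By Step 2, the outer part is at most $C(\lambda^{-2}R_1^{-1}+R_1^{-\alpha})\le C/t$. Therefore
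\[
H\le C\ln t\,\big(t^{1-\eta}\D+t^{3\eta-1}+t^{-2\alpha\eta}H\big).
\]
For large $t$ the last term is absorbed, and \eqref{loj} follows from $E\le CH$.
\end{proof}

\section{The rate of concentration}\label{sec:rate}

\subsection{First bounds on the parameters}
Let $U_i^t=\lambda^{-2}U_i((\cdot-\xi)/\lambda)$. Proposition \ref{decay}, \eqref{hell} and the triangle inequality in $L^2$ show that, for every function $0\le q\le1$,
\begin{equation}\label{match}
\Big|\Big(\int q\rho_i(t)\Big)^{1/2}-\Big(\int qU_i^t\Big)^{1/2}\Big|\le C_\eta t^{(\eta-1)/2}.
\end{equation}
The same holds for $\bar\rho$ and $\bar U^t$. Taking for $q$ the indicator function of $\{|x-\xi|>r\}$, we obtain
\begin{equation}\label{tails}
\int_{|x-\xi|>r}\rho_i(t)\le C(\lambda/r)^{2\alpha_i}+C_\eta t^{\eta-1},\qquad\lambda^{2\alpha}\le C_\eta t^{\alpha-1+\eta}.
\end{equation}
For the second bound, we took $r=\sqrt t$ and used the second moment.

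Let $M_1(t)=\int|x|\bar\rho(t)$, which is bounded on $[0,\infty)$. Since the center of mass is $0$,
\[
|\xi|+M_1\le C\int|x-\xi|\bar\rho\le C\int_0^\infty\min\big(1,\ (\lambda/r)^{2\alpha}+t^{-1/2},\ r^{-2}\big)\,dr .
\]
If $\alpha=1$, the last integral is $O(\lambda+t^{-1/4})$. If $\alpha<1$, splitting it at $r=\sqrt\lambda$ shows that it is $O(\lambda^{\alpha/2}+t^{-1/4})$. With \eqref{tails}, we conclude that for large $t$
\begin{equation}\label{M1}
|\xi|^2+M_1^2\le\begin{cases}Ct^{-a}\ \text{ for some }a>0,&\text{if }\alpha<1,\\ C(\lambda^2+t^{-1/2}),&\text{if }\alpha=1.\end{cases}
\end{equation}

\subsection{A Gaussian moment}
We put
\[
q_\tau(x)=1-e^{-|x|^2/4\tau},\qquad P_i(\tau,t)=\int q_\tau\rho_i(t),\qquad P=\sum_iP_i,\qquad P_U(\tau)=\int q_\tau\bar U.
\]
Then $4\tau P\le M_2$, and $4\tau P(\tau,0)\to M_2$ as $\tau\to\infty$. The function $\sqrt{q_\tau}$ has Lipschitz constant $O(\tau^{-1/2})$, so \eqref{match} gives
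\begin{equation}\label{PU}
\sqrt{P(\tau,t)}=\sqrt{P_U(\tau/\lambda^2)}+O\big(t^{(\eta-1)/2}+|\xi|\tau^{-1/2}\big).
\end{equation}
From $P_U(\tau)=\int_0^\infty\frac r{2\tau}e^{-r^2/4\tau}\big(\int_{|x|>r}\bar U\big)dr$ we get, as $\tau\to\infty$,
\begin{equation}\label{PU2}
P_U(\tau)\sim\kappa\,\Gamma(1-\alpha)(4\tau)^{-\alpha}\ \text{ if }\alpha<1,\qquad P_U(\tau)\sim\frac{\kappa\ln\tau}{4\tau}\ \text{ if }\alpha=1.
\end{equation}

\begin{Lem}\label{gauss}
Let $t,\tau>0$ and $T=t+\tau$. Then
\begin{multline*}
\big|T^{1-\alpha}\tau^\alpha P(\tau,t)-TP(T,0)\big|\\
\le CT^{1-\alpha}\int_0^t(T-s)^{\alpha-1}\Big[\frac{M_1(s)^2}{T-s}+\sum_{i:\,\alpha_i>\alpha}P_i(T-s,s)\Big]ds .
\end{multline*}
\end{Lem}

\begin{proof}
Let $\theta=T-s$ and $q=q_\theta$. Then $(\partial_s+\Delta)q=(1-q)/\theta$ and $\nabla q=x(1-q)/2\theta$. Hence
\[
2\theta\,k_q(x,y)=1-q(x)-q(y)+e(x,y),\qquad e(x,y)=\frac{(x\,q(y)-y\,q(x))\cdot(x-y)}{|x-y|^2}.
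\]
The function $e$ is symmetric. For $|y|\le|x|$, we write $xq(y)-yq(x)=(x-y)q(y)+y(q(y)-q(x))$. Since $q(y)\le|y|^2/4\theta$ and $|q(x)-q(y)|\le|x||x-y|/2\theta$, we find $|e|\le|x||y|/\theta$. Now \eqref{weak} gives
\begin{align*}
\theta\frac d{ds}P(T-s,s)&=\bar\beta-P-\frac1{8\pi}\Big(\sum_{i,j}a_{ij}\beta_i\beta_j-4\pi\sum_i\gamma_iP_i\Big)+O\Big(\frac{M_1^2}\theta\Big)\\
&=\sum_i\alpha_iP_i+O\Big(\frac{M_1^2}\theta\Big),
\end{align*}
because $\Lambda_I(\bb)=0$. Thus $\frac d{ds}(\theta^\alpha P)=\theta^{\alpha-1}\big[\sum_i(\alpha_i-\alpha)P_i+O(M_1^2/\theta)\big]$. It remains to integrate over $(0,t)$.
\end{proof}

\subsection{The populations with thinner tails}

\begin{Lem}\label{thin}
Let $\alpha<1$ and $\alpha_i>\alpha$. There are $a>0$ and a bounded function $\omega$, with $\omega(s)\to0$ as $s\to\infty$, such that
\[
P_i(\tau,s)\le C(1+s)^{-a}\tau^{-1}+\omega(s)\,s^{\alpha/2-1}\tau^{-\alpha/2}\qquad\text{for all }s,\tau>0.
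\]
\end{Lem}

\begin{proof}
Since $4\tau P_i\le M_2$, we may take $s$ large. Put $\vartheta(r,s)=\int_{|x|>r}\rho_i(x,s)\,dx$.

\step1{A differential inequality.}
Let $R_0$ be large, $|x|\ge R_0$ and $s\ge R_0^2$. By the second moment and $\varepsilon$-regularity, $\bar\rho(y,s)\le CR_0^{-2}$ for $|y|\ge R_0/2$. The mass in $\{|y|>|x|/2\}$ is $O(|x|^{-2})$. By \eqref{drift}, it contributes $O(1/R_0)$ to $x\cdot b_i[\br](x)$. For $|y|\le|x|/2$, we have $x\cdot(x-y)/|x-y|^2=1+O(|y|/|x|)$. Hence
\[
x\cdot b_i[\br]=-\gamma_i+O(1/R_0)\le-\gamma
\]
once $R_0$ is large. Integrating the $i$-th equation over $\{|x|>r\}$, we get
\begin{equation}\label{sub}
\vartheta_s\le\vartheta_{rr}+\frac{\gamma-1}r\vartheta_r\qquad(r\ge R_0,\ s\ge R_0^2).
\end{equation}

\step2{Comparison.}
We fix $\delta\in(0,1)$ with $(1-2\delta\alpha)\alpha_i\ge\alpha$, and then $0<\eta<\delta\min(\alpha/2,1-\alpha)$. Let $R(s)=s^{(1-\delta)/2}$. By \eqref{tails}, $(\lambda/R)^{2\alpha}\le Cs^{-1+\delta\alpha+\eta}$, and so $(\lambda/R)^{2\alpha_i}\le C/s$. As $\xi$ is bounded, \eqref{tails} also gives
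\begin{equation}\label{bdry}
\vartheta(R(s),s)\le Cs^{\eta-1}=o\big(R(s)^{-\alpha}s^{\alpha/2-1}\big).
\end{equation}
If $Y>0$ is a radial solution of the heat equation in $\rt$, then $Z=r^{-\alpha}Y$ satisfies
\[
Z_s-Z_{rr}-\frac{\gamma-1}rZ_r=\frac{\alpha^2}{r^2}Z>0.
\]
Given $\epsilon>0$, we take $Y=\epsilon\,e^{s\Delta}|x|^{\alpha-2}+C_\epsilon s^{-1}e^{-r^2/4s}$. Note that $e^{s\Delta}|x|^{\alpha-2}\asymp(s+r^2)^{\alpha/2-1}$. By \eqref{bdry}, $\vartheta\le Z$ on $r=R(s)$ for $s\ge s_0(\epsilon)$, whatever the value of $C_\epsilon\ge0$. We take $s_0$ so large that \eqref{sub} holds for $s\ge s_0$, $r\ge R(s)$. Since $r^2\vartheta(r,s_0)\to0$ as $r\to\infty$, we can choose $C_\epsilon$ so that $\vartheta\le Z$ for $s=s_0$, $r\ge R(s_0)$. Finally $\vartheta\le M_2r^{-2}$.

The maximum principle gives $\vartheta\le Z$ for $s\ge s_0$, $r\ge R(s)$. Now $Z\le r^{-\alpha}(C\epsilon s^{\alpha/2-1}+C_\epsilon s^{-1})$ and $\epsilon$ is arbitrary. Therefore
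\[
\omega_0(s):=\sup_{r\ge R(s)}r^\alpha s^{1-\alpha/2}\vartheta(r,s)\to0\qquad\text{as }s\to\infty.
\]

\step3{Conclusion.}
We split $P_i=\int_0^\infty\frac r{2\tau}e^{-r^2/4\tau}\vartheta\,dr$ at $R=R(s)$ and obtain
\[
P_i(\tau,s)\le\frac1{4\tau}\int\min(|x|^2,R^2)\bar\rho(s)+C\omega_0(s)s^{\alpha/2-1}\tau^{-\alpha/2}.
\]
By \eqref{PU}, \eqref{PU2} and \eqref{tails}, the integral is at most
\[
CR^2P(R^2,s)\le C\big(R^{2-2\alpha}\lambda^{2\alpha}+R^2s^{\eta-1}+|\xi|^2\big)\le C\big(s^{\eta-\delta(1-\alpha)}+|\xi|^2\big).
\]
By \eqref{M1}, this decays like a negative power of $s$.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
The convergence to $\bU$ is Proposition \ref{profile}, and it implies $\|\bar\rho\|_\infty\sim\lambda^{-2}$. The bound in $L^1$ follows from Proposition \ref{decay} and Pinsker's inequality. It remains to find $\lambda(t)$; then $\xi\to0$ by \eqref{M1}. We let $t\to\infty$ with
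\[
\tau=t^{1-\delta},\qquad T=t+\tau\sim t,\qquad0<\delta<1,\qquad0<\eta<\delta\alpha .
\]

\medskip\noindent{\bf Case (a): $\alpha<1$.}
Take $a\in(0,1)$ for which both \eqref{M1} and Lemma \ref{thin} hold, and let $\delta=a$. The right side in Lemma \ref{gauss} is at most
\[
CT^{1-\alpha}\int_0^t(T-s)^{\alpha-2}(1+s)^{-a}ds+C\int_0^1\omega(Tu)\,u^{\alpha/2-1}(1-u)^{\alpha/2-1}du .
\]
Splitting at $s=t/2$ shows that the first term is $O(t^{-a+\delta(1-\alpha)})=o(1)$. The second tends to $0$ by dominated convergence. Hence $T^{1-\alpha}\tau^\alpha P(\tau,t)\to M_2/4$.

We now multiply \eqref{PU} by $(T^{1-\alpha}\tau^\alpha)^{1/2}$. The square of the error term becomes $O(t^{\eta-\delta\alpha}+t^{-a+\delta(1-\alpha)})=o(1)$. By \eqref{PU2},
\[
\kappa\,\Gamma(1-\alpha)\,\lambda(t)^{2\alpha}(4t)^{1-\alpha}\to M_2,
\]
which is assertion (a).

\medskip\noindent{\bf Case (b): $\alpha=1$.}
Now all $\alpha_i=1$. By \eqref{PU} and \eqref{PU2},
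\[
\sqrt{4\tau P(\tau,t)}=(1+o(1))\sqrt{\kappa\lambda^2\ln(\tau/\lambda^2)}+o(1)+O(|\xi|).
\]
The left side and $\xi$ are bounded, so the choice $\delta=1/2$ gives $\lambda^2\ln t\le C$. By \eqref{M1}, $\xi\to0$ and $M_1(s)^2\le C/\ln(2+s)$. For every $\delta\in(0,1)$, we therefore have
\[
4\tau P(\tau,t)=(1-\delta)\kappa\lambda^2\ln t+o(1).
\]
On the other hand, Lemma \ref{gauss} gives
\[
|4\tau P(\tau,t)-M_2|\le o(1)+C\int_0^t\frac{ds}{(T-s)\ln(2+s)}\le o(1)+C\delta,
\]
with $C$ independent of $\delta$. We let $t\to\infty$ and then $\delta\to0$, and obtain $\kappa\lambda^2\ln t\to M_2$. Since $\kappa=\bar\beta^{\,2}/\pi$, this is assertion (b). \qed

\section{Appendix}

Here $A\ge0$ and $\bb$ is critical, so $A$ is irreducible and all $\gamma_i>2$.

\begin{proof}[Proof of Proposition \ref{steady}]
Let $\bU$ be any steady state.

\step1{Masses and decay.}
By Lemma \ref{ancient}, its mass vector $\mm\ne0$ satisfies $\Lambda(\mm)\le0$. By \eqref{vertices} and criticality, $\Lambda>0$ on $[0,\bb]\setminus\{0,\bb\}$. Hence $\mm=\bb$.

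We have $U_i=C_i\exp(\sum_ja_{ij}u_j)$ with $C_i>0$ and $u_j(x)=-\frac1{2\pi}\int(\ln|x-y|-w(y))U_j(y)\,dy$. By \eqref{log} with $x$ and $y$ exchanged, dominated convergence on $\{|x-y|>1\}$ and the boundedness of $U_j$, we get $u_j/w\to-\beta_j/2\pi$ as $|x|\to\infty$. Thus $U_i\le C(1+|x|)^{-2-\alpha}$, and \eqref{liouville} holds. With this decay, \eqref{log} and dominated convergence give $N*U_j+\frac{\beta_j}{2\pi}\ln|x|\to0$. So $|x|^{\gamma_i}U_i$ has a positive finite limit. Smoothness follows from elliptic regularity.

\step2{Symmetry.}
We use moving planes in the integral form of \cite{CLO}. Let $\Sigma_\ell=\{x_1>\ell\}$, and let $x^\ell$ be the reflection of $x$ in $\partial\Sigma_\ell$. The functions $\Theta_i^\ell(x)=\ln U_i(x)-\ln U_i(x^\ell)$ are bounded. On $\Sigma_\ell$ they satisfy
\begin{equation}\label{mp}
\Theta_i^\ell(x)=\sum_j\frac{a_{ij}}{2\pi}\int_{\Sigma_\ell}\ln\frac{|x-y^\ell|}{|x-y|}\,\big(U_j(y)-U_j(y^\ell)\big)\,dy .
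\end{equation}
The kernel is positive. For $\ell$ bounded from below, it is at most $C(w(y)+\ln_+\frac1{|x-y|})$. Since $U_j(y)-U_j(y^\ell)\le U_j(y)\Theta^\ell_j(y)_+$, the Cauchy-Schwarz inequality gives
\[
\max_i\sup_{\Sigma_\ell}(\Theta_i^\ell)_+\le C\sqrt{\varsigma(\ell)}\,\max_i\sup_{\Sigma_\ell}(\Theta_i^\ell)_+,\qquad\varsigma(\ell):=\sum_j\int_{\Sigma_\ell\cap\{\Theta_j^\ell>0\}}U_j .
\]
So all $\Theta_i^\ell\le0$ on $\Sigma_\ell$ whenever $\varsigma(\ell)$ is small, and in particular for large $\ell$. Let $\ell_*$ be the least number such that these inequalities hold for all $\ell\ge\ell_*$. It is finite because $\bU$ decays.

If all $\Theta_i^{\ell_*}<0$ on $\Sigma_{\ell_*}$, then $\varsigma(\ell)\to0$ as $\ell\to\ell_*$ by dominated convergence. This contradicts minimality. Hence some $\Theta_i^{\ell_*}$ vanishes at a point of $\Sigma_{\ell_*}$. By \eqref{mp} and irreducibility, all $\Theta_j^{\ell_*}$ then vanish identically.

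Thus $\bU$ has an axis of symmetry in every direction. All these axes contain the barycenter of the bounded set $\{U_1>\frac12\max U_1\}$, so $\bU$ is radial about that point. We take it as the origin and put $\mu_j(r)=\int_{B_r}U_j$. Then
\begin{equation}\label{ode}
(\ln U_i)'=-\frac1{2\pi r}\sum_ja_{ij}\mu_j<0.
\end{equation}

\step3{Uniqueness.}
Let $\tilde{\bU}$ be a second radial steady state, with mass functions $\tilde\mu_i$, and put $q_i=U_i/\tilde U_i$. Define $l_i(r)$ by $\mu_i(l_i(r)r)=\tilde\mu_i(r)$. Then $l_i$ extends to a positive continuous function on $[0,\infty]$, with
\[
l_i(0)=q_i(0)^{-1/2},\qquad l_i(\infty)=q_i(\infty)^{1/(2\alpha_i)}.
\]
After a dilation of $\bU$, we may assume $\max_i\max_{[0,\infty]}l_i=1$. Then $\mu_j\ge\tilde\mu_j$ for all $j$. By \eqref{ode}, each $q_i$ is non-increasing.

Suppose $q_i$ is not constant. As $U_i$ and $\tilde U_i$ have the same mass, $q_i(0)>1>q_i(\infty)$ and $\mu_i>\tilde\mu_i$ on $(0,\infty)$. Hence $l_i<1$ on $[0,\infty]$. By our normalization, this cannot hold for all $i$. So some $q_i$ is constant, and then $q_i\equiv1$. By \eqref{ode}, $\mu_j=\tilde\mu_j$ whenever $a_{ij}>0$. Irreducibility gives $\bU=\tilde{\bU}$.
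\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Since $\iint N(x-y)^2U_i(x)U_j(y)\,dxdy<\infty$, the form is given by a compact self-adjoint operator on $\mathcal H$. It is therefore enough to show that $\B(\bU\bm g,\bU\bm g)<\|\bm g\|^2$ for every non-zero $\bm g\perp\mathcal Z$. Both forms and the space $\mathcal Z$ are invariant under rotations and reflections, so we may treat each angular Fourier mode separately.

\step1{The modes $k\ge1$.}
Let $g_i=p_i(r)\cos k\theta$; the sine is treated in the same way. We have $\|\bm g\|^2=\pi\sum_i\int_0^\infty p_i^2U_i\,r\,dr$. With $\chi(r,s)=\min(r,s)/\max(r,s)$, the Fourier expansion of $N$ gives
\[
\B(\bU\bm g,\bU\bm g)=\frac\pi{2k}\sum_{i,j}a_{ij}\int_0^\infty\!\!\int_0^\infty\chi^k\,p_i(r)p_j(s)\,U_i(r)U_j(s)\,rs\,drds .
\]
Let $\zeta_i=-U_i'/U_i>0$. By \eqref{ode} and integration by parts,
\[
\zeta_i(r)=\frac12\sum_ja_{ij}\int_0^\infty\chi(r,s)\zeta_j(s)U_j(s)\,s\,ds.
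\]
We use $2p_i(r)p_j(s)\le p_i(r)^2\frac{\zeta_j(s)}{\zeta_i(r)}+p_j(s)^2\frac{\zeta_i(r)}{\zeta_j(s)}$ and then $\chi^k\le\chi$. This gives $\B(\bU\bm g,\bU\bm g)\le\|\bm g\|^2/k$. For $k=1$, equality and irreducibility force all $p_i/\zeta_i$ to equal one constant, so that $\bm g\in\mathcal Z$.

\step2{The radial mode.}
Put $m_i(r)=\int_0^rU_ig_i\,s\,ds$. Orthogonality to the constants gives $m_i(\infty)=0$, and
\[
\|\bm g\|^2=2\pi\sum_i\int_0^\infty\frac{(m_i')^2}{rU_i}dr,\qquad\B(\bU\bm g,\bU\bm g)=2\pi\sum_{i,j}a_{ij}\int_0^\infty m_im_j\frac{dr}r .
\]
Let $y_i=r^2U_i$ and $v_i=m_i/y_i$. Then $y_i'=rU_iz_i^0$, and $(z_i^0)'=-\sum_ja_{ij}y_j/r$ by \eqref{ode}. Moreover
\[
\frac{(m_i')^2}{rU_i}=r^3U_i(v_i')^2+z_i^0\,(y_iv_i^2)'.
\]
By the Cauchy-Schwarz inequality, $y_iv_i^2=m_i^2/y_i\to0$ as $r\to0$ and as $r\to\infty$. Integrating by parts, we obtain
\[
\frac{\|\bm g\|^2-\B(\bU\bm g,\bU\bm g)}{2\pi}=\sum_i\int_0^\infty r^3U_i(v_i')^2dr+\frac12\sum_{i,j}a_{ij}\int_0^\infty y_iy_j(v_i-v_j)^2\frac{dr}r .
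\]
This is positive unless all $v_i$ equal one constant. In that case $\bm g$ is a multiple of $\bm z^0$.
\end{proof}

\end{document}
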